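\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newenvironment{proof}{\noindent\textbf{Proof: }\ignorespaces}
  {\hspace*{\fill}$\Box$\medskip}
\newcommand\R{\mathbb R}
\newcommand\eps{\varepsilon}
\newcommand\II{\mathrm{II}}

\title{A Smooth Saddle That Does Not Fit in Space:\\ How Flat Strips Insulate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a $C^\infty$ metric of nonpositive Gaussian curvature on the plane
such that no neighborhood of the origin has a $C^\infty$ isometric immersion in
$\R^3$. This settles the nonpositively curved case of the smooth local isometric
embedding problem. The smooth counterexamples found earlier this year come with
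no restriction on the sign of the curvature.

The proof rests on how paper bends. An intrinsically flat strip is ruled, and a
rule segment is determined by its endpoints. We show that such a strip is
therefore almost opaque to short waves in the negatively curved regions beside
it. Infinitely many nested strips force bounds on all derivatives of an
immersion, and a tiny bump in the metric violates those bounds.
\end{abstract}

\section{Introduction}

Take an abstract surface and cut out a piece around one point, as small as you
like. Can the piece be built in space, without stretching and without creases?
This is the \emph{local isometric embedding problem}. It goes back to Schlaefli
in 1873 and appears in both of Yau's problem lists \cite{Yau82,Yau93}. Janet and
Cartan answered yes for analytic metrics. For smooth metrics the answer is also
yes where the Gaussian curvature $K$ is nonzero; see \cite{HH}.

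The difficulty is at the zeros of $K$, where the problem divides into three
cases. If $K\ge0$, Lin \cite{Lin85} found embeddings of any prescribed finite
smoothness. If $K$ changes sign, he found them when $\nabla K\ne0$ \cite{Lin86}.
If $K\le0$, Han, Hong, and Lin \cite{HHL} found them under a nondegeneracy
condition on the zeros. The classical counterexamples, by Pogorelov \cite{Pog}
and by Nadirashvili and Yuan \cite{NY08}, use metrics that are only $C^{2,1}$.
This year OpenAI \cite{OAI} gave a smooth metric with no smooth local immersion,
and a second paper \cite{C2} excluded even $C^2$ immersions. Neither theorem
restricts the sign of $K$, and the second works with an equation of mixed type.

The case $K\le0$ has, to our knowledge, remained open, and there is reason to
expect a positive answer. The equation is weakly hyperbolic, so it has no elliptic
region to make solutions rigid. Poznyak \cite{Poz} even proved that, when $K<0$,
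every geodesic disk of a complete simply connected surface can be immersed. On the
other hand, Colombini and Spagnolo \cite{CS} found \emph{linear} weakly hyperbolic
equations with no local solutions. A nonlinear equation might escape such an
obstruction, because a solution can carry short waves whose interactions cancel it.

\paragraph{Our results.}
We prove that the answer for $K\le0$ is no (Theorem~\ref{main}). The metric is
complete and is flat outside a compact set.

The main task is to keep the short waves out. For this we take an idea from
Demaine, Demaine, Hart, Price, and Tachi \cite{DDHPT}. They proved that a pleated
origami model cannot exist by looking at the paper between the creases: it is
ruled, and its rule segments run to the boundary, so what happens on the boundary
controls what happens inside. We replace their creases by thin negatively curved
\emph{channels}. The rule segments between two channels still run from one to the
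other. Their directions are therefore as regular as the positions of their
endpoints, which is better than a wave equation would suggest. This gain makes
each flat strip an insulator.

A wave trapped in a channel travels along it. We let the channels fade out toward
two tips, where trapped waves would be amplified without bound. So a smooth
immersion has no short waves in the central channel, either above or below its
midpoint. But a small bump at the midpoint must emit such waves in one of the two
directions. It follows that the second fundamental form vanishes at points where
these structures accumulate.

Two other ingredients are borrowed. The two-zone energy in Section~\ref{edge}
is of a kind standard for weakly hyperbolic equations, as in \cite{CJS}. The last
step, forcing planar points along a closed curve to contradict the total curvature
inside, follows a preprint of Nadirashvili and Yuan \cite{NY02}; see also Khuri
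\cite{Khu}.

\section{Structure of Nearly Flat Surfaces}\label{structure}

We use metrics $g=e^{2\sigma}(dx^2+dy^2)$ and write $z=x+iy$. Then
$K\,dA=-\Delta\sigma\,dx\wedge dy$, so $K\le0$ means $\Delta\sigma\ge0$. The symbol
$\nabla$ refers to $g$, and $D$ to the coordinates. Let $B_r$ be the disk $|z|<r$.

Suppose $X$ is an isometric immersion with normal $\mathbf n$ and second
fundamental form $\II$, and $\mathbf e$ is a unit vector. The height
$u=X\cdot\mathbf e$ has Hessian $(\mathbf n\cdot\mathbf e)\II$, so it solves the
Darboux equation
\begin{equation}\label{darboux}
\det\nabla^2u=K\,(1-|\nabla u|^2).
\end{equation}

\begin{definition}
A smooth solution $u$ of \eqref{darboux} on $B_2$ is \emph{$M$-tame} if
$\|Du\|_{C^9}\le M$ and, with $q=\log|\nabla u|$, we have everywhere
\[
1/M\le|\nabla u|\le1-1/M,\qquad |q_x|\le2|q_y|,\qquad |dq(\nabla u)|\ge1/M .
\]
\end{definition}

A tame solution is smooth, but its derivatives of order above ten may be
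arbitrarily large. Next we define the curvature that will control them.

\begin{definition}
Let $w(y)=(1-y^2)^2/1000$. The \emph{spindle} is the set of points
$(x,y)=(\zeta w(y),y)$ with $|\zeta|,|y|\le1$. Its \emph{channels} are the sets
$\zeta\in I_i$, $i\in\mathbb Z$, where
\[
I_0=(-\tfrac14,\tfrac14),\qquad
I_j=\Big(1-\frac1{2j},\,1-\frac1{2j+1}\Big),\qquad I_{-j}=-I_j\quad(j\ge1).
\]
Between consecutive channels lie the \emph{flat strips}.

Put $\kappa(\xi)=\exp(-\log^2\xi)$ for $0<\xi\le1$, and $\kappa(0)=0$. If
$I_i=(l,r)$, let $\alpha_i(\zeta)=\kappa(\zeta-l)^2\kappa(r-\zeta)^2$ on $I_i$ and
$\alpha_i=0$ elsewhere. Fix a smooth nondecreasing function $\chi_*$ equal to $0$
on $(-\infty,0]$ and to $1$ on $[1,\infty)$. With $\nu=1/(1-|y|)$ and
$0<\eps\le1$, set
\[
a(\zeta,y)=\eps\sum_i\alpha_i(\zeta)\,e^{-G_i(\nu)},\qquad
G_i(\nu)=\int_1^\nu\chi_*(r-10|i|-5)\log r\,dr .
\]
Let $\mu_0=a/w$ in the spindle and $\mu_0=0$ outside it.
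\end{definition}

Thus $\mu_0\,dx\wedge dy=a\,d\zeta\wedge dy$. The outer channels are weaker, but
they begin to fade closer to the tips.

\begin{lemma}\label{spindle}
The function $\mu_0$ is smooth, nonnegative, and positive at the origin. Moreover:
\begin{enumerate}
\item[(a)] every derivative of $a$ is $O(\eps\nu^{-N})$ for every $N$;
\item[(b)] $|\partial_y^ka|\le C_k\nu^{3k}a$, and $a_y\le0$ for $y\ge-\frac12$;
\item[(c)] $-a_y=a\,\nu^2\log\nu$ in the channels with $|i|\le j$, wherever $y>0$
and $\nu\ge10j+6$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (b) and (c) follow by differentiation. The function $\kappa$ vanishes to
infinite order at $0$, so every derivative of $\alpha_i$ is $O(|i|^{-N})$ for every
$N$. This gives (a) in channels with $|i|\ge\nu/20$. In the other channels,
$G_i(\nu)\ge\nu/4$ once $\nu$ is large. So $a$ vanishes to infinite order at
$|\zeta|=1$ and at $|y|=1$. Changing to the variables $(x,y)$ costs only powers
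of $\nu$.
\end{proof}

\paragraph{Standing assumptions.}
Through Section~\ref{bump} we fix $M$, an integer $m\ge10$, and a nonzero smooth
radial function $\chi_1$ supported in $B_1$. For large $\lambda_*$, the \emph{bump}
is $\sigma_1(z)=\lambda_*^{-m}\chi_1(\lambda_*z)$. We assume that
\begin{equation}\label{standing}
|\sigma|\le1\quad\text{and}\quad\Delta\sigma=\mu_0+\Delta\sigma_1\quad\text{on }B_3,
\end{equation}
and that $u$ is $M$-tame. The function $\sigma_0=\sigma-\sigma_1$ is the potential
of $\mu_0$ plus a bounded harmonic function, so each of its derivatives is
uniformly bounded on $B_2$. Constants never depend on $\sigma$, $u$, or
$\lambda_*$ unless we say so.

Let $t=\iota q$, with the sign $\iota=\pm1$ chosen so that $t_y>0$. Tameness bounds
$t_y$ from below, and $|w'|<1/100$. So we may use $(\zeta,t)$ as coordinates and
regard $y$ as an unknown function $y(\zeta,t)$. It is smooth up to the tips, with
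$y_t\asymp1$ and $|y_\zeta|\le3w$.

Let $t_0$ and $t_1$ be the values of $t$ at the origin and at the upper tip. Fix a
small $\delta>0$, and take $\lambda_*$ so large that the bump is supported in
$|t-t_0|<\delta/2$. Until Corollary~\ref{bounds} we work in the \emph{upper region}
$t_0+\delta/2\le t\le t_1$. There $\sigma=\sigma_0$ and $y\ge-\frac12$. Put
$T(t)=1/(1-y(0,t))$. Then
\[
\Big|\frac1{1-y}-T\Big|\le\frac1{10},\qquad \nu\asymp T,\qquad
w\asymp T^{-2},\qquad T'\asymp T^2 .
\]

\begin{proposition}\label{system}
If $\eps$ is small enough in terms of $M$ and $m$, there is a smooth function
$\varphi(\zeta,t)$ such that
\begin{equation}\label{eqs}
\varphi_\zeta=h\,a\,y_t-\iota c,\qquad y_\zeta=wF-a\,y_t^2\,G .
\end{equation}
Here $h=e^{-2q}-1$ depends only on $t$, and $c(\zeta,y)=\int_y^1a\,dy$. The
functions $F$ and $G$ are smooth in $(\zeta,t,y,\varphi,\varphi_t)$, and each of
their partial derivatives is bounded along the solution. Also $h\asymp1$,
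$\partial F/\partial\varphi_t\asymp1$, and $y,\varphi$ are bounded in $C^9$.
\end{proposition}

\begin{proof}
Let $f_1,f_2$ be the positive orthonormal frame with $\nabla u=e^qf_2$, and let
$\psi$ be the angle from the $x$-axis to $f_1$. The dual coframe satisfies
$\eta_1+i\eta_2=e^{\sigma-i\psi}dz$. The connection form is $\varpi=d\psi+\omega$,
where $\omega=\sigma_x\,dy-\sigma_y\,dx$. The covariant differential of $\nabla u$
is $e^q(dq\,f_2-\varpi f_1)$. So the symmetry of the Hessian and equation
\eqref{darboux} say that
\begin{equation}\label{forms}
dq\wedge\eta_2=\varpi\wedge\eta_1,\qquad dq\wedge\varpi=-ha\,d\zeta\wedge dy .
\end{equation}

Let $\Gamma(\zeta,y)$ be the integral of $\omega$ along a line of constant $\zeta$,
from the upper tip to height $y$. Then $\omega-d\Gamma$ is a multiple of $d\zeta$.
It vanishes at $y=1$ and has differential $a\,d\zeta\wedge dy$, so it equals
$c\,d\zeta$. Set $\varphi=\iota(\psi+\Gamma)$, so that
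$\iota\varpi=d\varphi+\iota c\,d\zeta$. The second equation of \eqref{forms} is now
the first of \eqref{eqs}.

Put $\tau=\zeta w'+i$ and $n=(1-i\varphi_t)e^{-i\psi}$. Then $z_\zeta=w+\tau y_\zeta$
and $z_t=\tau y_t$, and the first equation of \eqref{forms} reads
\[
\operatorname{Im}(nz_\zeta)=-ha\,y_t^2\operatorname{Re}(e^{-i\psi}\tau).
\]
Because $|z_\zeta|\asymp w$ and $a=O(\eps w)$, the number $nz_\zeta$ is nearly real.
Since $\operatorname{Im}(\tau\bar z_\zeta)=w$, it follows that
$|\operatorname{Im}(n\tau)|\asymp1$. Solving for $y_\zeta$ gives the second equation
of \eqref{eqs}, with
\[
F=-\frac{\operatorname{Im}n}{\operatorname{Im}(n\tau)},\qquad
G=\frac{h\operatorname{Re}(e^{-i\psi}\tau)}{\operatorname{Im}(n\tau)},\qquad
\frac{\partial F}{\partial\varphi_t}=\frac1{\operatorname{Im}(n\tau)^2}.
\]
The $C^9$ bounds follow from tameness.
\end{proof}

In a flat strip, $a=c=0$, so $\varphi$ is constant on each level curve of $t$. When
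$u$ is a height function, these curves are the rule segments, and the equation
expresses that the tangent plane is constant along each of them. In a channel,
\eqref{eqs} is a wave equation, and we think of decreasing $t$ as time.

\section{How Waves Reach the Edge of a Channel}\label{edge}

We first show that a short wave barely moves the edge of its channel. The statement
is linear. In it $\xi$ is the distance from the edge, and $\|\cdot\|$ is the $L^2$
norm in $t\in\R$.

\begin{lemma}\label{trace}
Let $L$ be larger than an absolute constant. On $[0,L^{-3}]\times\R$, let
$b,A,\beta$ have absolute values and Lipschitz constants at most $L$, with
$b,A\ge1/L$. Suppose that smooth compactly supported functions $v,p$ satisfy
\[
v_\xi=bp+\kappa^2\beta v_t+r_1,\qquad p_\xi=\kappa^2(Av_t)_t+\kappa r_2,
\]
and put
$\mathcal E=\int\big(\|p\|^2+\kappa^2\|v_t\|^2+\|\partial_tr_1\|^2+\|r_2\|^2\big)\,d\xi$.
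Then, for $0<\eta\le1$,
\[
\|v(0,\cdot)\|_{H^{1/2}}^2\le\eta\,\mathcal E
+\exp\!\big(C\log^4(L/\eta)\big)\,\|v(0,\cdot)\|_{H^{-1}}^2 ,
\]
where $C$ is absolute.
\end{lemma}

\begin{proof}
Write $L_1$ for any quantity $\exp(C\log^2L)$. Let $P$ be a Littlewood--Paley
projection in $t$ to a dyadic frequency $\lambda\ge L_1$. If $f$ has Lipschitz
constant $L$, the operators $\lambda[P,f]$ and $\partial_t[P,f]$ have norm $O(L)$
on $L^2$. So $Pv$ and $Pp$, which we now call $v$ and $p$, satisfy the same system
with sources $e_1,e_2$ such that
\[
\int e^2\,d\xi\le CL^2\mathcal E,\qquad
e:=\lambda\|e_1\|+\|\partial_te_1\|+\|e_2\| .
\]
Also $\|v_t\|\asymp\lambda\|v\|$. Define $I=\int(bp^2+\kappa^2Av_t^2)\,dt$ and
$J=\int pv\,dt$. Then $|J|\le CLI/(\kappa\lambda)$, and integration by parts gives
\begin{align}
I'&=2\kappa\kappa'\!\int Av_t^2\,dt+O\big(L^3I+L\kappa e\sqrt I\,\big),\label{Iprime}\\
J'&=\int(bp^2-\kappa^2Av_t^2)\,dt+O\big(L^2\kappa I+Le\sqrt I/\lambda\big).\label{Jprime}
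\end{align}

The function $H=\kappa'/\kappa^2=2|\log\xi|/(\xi\kappa)$ decreases from $+\infty$.
Define $\xi_0$ by $H(\xi_0)=\lambda/L^2$, and write $\kappa_0=\kappa(\xi_0)$. Since
$\lambda\ge L_1$, we have $\xi_0<L^{-3}/2$ and
$|\log\xi_0|\ge\frac12\sqrt{\log\lambda}$.

For $\xi\ge\xi_0$, the quantity $N=I/\kappa+HJ$ is comparable to $I/\kappa$. In $N'$,
the main terms of \eqref{Iprime} and \eqref{Jprime} cancel the term $-HI$. What
remains is
\[
|N'|\le C\big(L^3+L|H'|/\lambda\big)N+CLe\sqrt{\kappa N}.
\]
The coefficient of $N$ has bounded integral over $[\xi_0,L^{-3}]$. By averaging,
$N\le L_1\mathcal E$ at some point of $[L^{-3}/2,L^{-3}]$. Gronwall's inequality
then gives $I(\xi_0)\le L_1\kappa_0\mathcal E$.

For $\xi\le\xi_0$, we discard the nonnegative main term of \eqref{Iprime} and
integrate down from $\xi_0$. This gives $I\le L_1\kappa_0\mathcal E$ on all of
$[0,\xi_0]$. Integrating the equation for $v_\xi$ over this interval,
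\[
\lambda\|v(0)\|^2\le L_1\mathcal E\Big(\frac1{\kappa_0\lambda}
+\xi_0^2\kappa_0\lambda+\frac1\lambda\Big).
\]
Now $\kappa_0\lambda=2L^2|\log\xi_0|/\xi_0$. So the right side is at most
$L_1\sqrt{\xi_0}\,\mathcal E\le L_1\exp(-\frac14\sqrt{\log\lambda})\,\mathcal E$.

The sum of these bounds over dyadic $\lambda\ge\exp(C\log^4(L/\eta))$ is less than
$\eta\,\mathcal E$ by any desired absolute factor. The lower frequencies are bounded
by the $H^{-1}$ term.
\end{proof}

\section{Flat Strips Insulate}\label{insulate}

We will bound the $t$-derivatives of $y$ and $\varphi$ by induction on their order,
on an increasing sequence of rectangles. Let $\zeta_j=1-1/(2j+1)$ be the outer edge
of channel $j$. For real $r\ge1$ and integers $j\ge1$, put
\[
Q_r=\big\{t:\ t\ge t_0+\tfrac\delta2(1+\tfrac1r),\ \ T(t)\le10r+10\big\},\qquad
\Omega_j=[-\zeta_j,\zeta_j]\times Q_j .
\]
The statement to be proved is that, for all $j$, the norms over $\Omega_j$ satisfy
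\begin{equation}\tag{$\mathrm H_s$}
\|\partial_t^sy\|_{L^2_tL^\infty_\zeta}+\|\sqrt a\,\partial_t^{s+1}y\|_{L^2}
+\|\partial_t^{s+1}\varphi\|_{L^2}\le Ce^{Cj}.
\end{equation}
From here on, $C$ may depend on $M,m,\eps,\delta,s$, but not on $j$. The statement
holds for $s\le7$ by Proposition~\ref{system}. We fix $s\ge8$, assume it for all
smaller orders, and write
\[
V=\partial_t^sy,\qquad W=V_t,\qquad \Phi=\partial_t^{s+1}\varphi .
\]

\begin{definition}
A function is \emph{lower order} if its norm in $L^2(\Omega_j)$ is at most $Ce^{Cj}$
for every $j$. We write $\ell$ for any such function. We write $\Lambda_j$ for any
nonnegative function of $t$ with $\int_{Q_{j+1}}\Lambda_j\le Ce^{Cj}$. A sequence of
constants is \emph{moderate} if it is at most $\exp(C\log^C(j+2))$.
\end{definition}

Moderate sequences are closed under products and under
$L\mapsto\exp(C\log^4L)$. For $t\in Q_{j+1}$ we have $G_j(\nu)\le C\log(j+2)$.
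Hence $1/a$ is moderate on the middle third of channel $j$.

\begin{lemma}\label{linear}
We have
\begin{align}
V_\zeta&=b\,\Phi+a\beta W+\gamma V+R,\label{Veq}\\
\Phi_\zeta&=ahW_t+\big((s+2)a_yhy_t+O(a)\big)W+S.\label{Phieq}
\end{align}
Here $b,\beta,\gamma$ are bounded in $C^2$, $b\asymp T^{-2}$, $R$ is lower order, and
\[
|R_t|\le C(|V|+|\Phi|)+\ell,\qquad |S|\le CT^Ca\,(|V|+\ell).
\]
Define $\rho=\exp(-\int_0^\zeta\gamma\,d\zeta)$ and the \emph{energy}
$E_j(t)=\int_{-\zeta_j}^{\zeta_j}\rho\,(b\Phi^2+ahW^2)\,d\zeta$. Then
\begin{equation}\label{poincare}
\sup_{|\zeta|\le\zeta_j}V^2\le CE_j+\Lambda_j\qquad\text{on }Q_{j+1}.
\end{equation}
\end{lemma}

\begin{proof}
By induction and the Sobolev inequality in $t$, the $t$-derivatives of $y$ up to
order $s-2$ are at most $Ce^{Cj}$ on $\Omega_j$. The same holds for $\varphi$ up to
order $s-3$: the first equation of \eqref{eqs} bounds their $\zeta$-derivatives, and
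the Sobolev inequality bounds their averages in $\zeta$.

Write the second equation of \eqref{eqs} as $y_\zeta=\mathcal F$, and differentiate
it $s$ times in $t$. This gives \eqref{Veq}, with $b=\mathcal F_{\varphi_t}$,
$a\beta=\mathcal F_{y_t}$, and $\gamma=\mathcal F_y+s(a\beta)_t$. Since
$a=O(\eps w)$, we have $b\asymp w$ if $\eps$ is small in terms of $M$ and $m$.
Differentiating the first equation $s+1$ times gives \eqref{Phieq}. Every
coefficient in $S$ contains a factor $\partial_y^ka$ with $k\ge0$, because $c_y=-a$.

The terms of $R$, $R_t$, and $S$ are products of derivatives of $y$ and $\varphi$,
with bounded coefficients. A factor of order $k$ uses at least $k-1$ of the at most
$s+1$ differentiations. As $s\ge8$, at most one factor has order $s-2$ or more. If
that factor is $V$ or $\Phi$, the others have order at most three and are bounded.
Otherwise the product is lower order, by induction. Neither $V$ nor $\Phi$ occurs in
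$R$. With Lemma~\ref{spindle}(b), this proves the stated bounds.

For \eqref{poincare}, integrate $(\rho V)_\zeta=\rho(b\Phi+a\beta W+R)$ from a
starting point in the middle third of channel $j$, and average over the starting
point. The average of $V^2$ there is at most a moderate multiple of
$\int aV^2d\zeta$, and $(\mathrm H_{s-1})$ bounds the integral of this over
$Q_{j+1}$.
\end{proof}

We measure the energy by
\[
X_j=\int_{Q_j}e^{\theta T}\,T^2E_j\,dt ,
\]
where the constant $\theta>0$ will be chosen in the next section. The next
proposition says that almost none of this energy crosses a flat strip.

\begin{proposition}\label{flux}
Let $f=e^{\theta T}f_0$, where $f_0(t)$ is supported in $Q_{j+1/2}$ and has moderate
supremum and Lipschitz constant. Then at $\zeta=\pm\zeta_j$,
\[
\Big|\int fW\Phi\,dt\Big|+\Big|\int f\Phi^2\,dt\Big|+\Big|\int fV\Phi\,dt\Big|
\le\frac{X_{j+1}}j+Ce^{Cj}.
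\]
\end{proposition}

\begin{proof}
The two signs are alike, so consider the flat strip $[\zeta_j,\zeta']$ between
channels $j$ and $j+1$. Let $\chi=e^{\theta T/2}\chi_0$, where the cutoff $\chi_0$
equals $1$ on $Q_{j+1/2}$, is supported in $Q_{j+1}$, and has moderate first and
second derivatives. Below, $L$ denotes moderate constants.

Next to either edge of the strip, write $a=\kappa(\xi)^2a_*$, where $\xi$ is the
distance into the adjacent channel. On the nearer half of that channel, $a_*$,
$1/a_*$, and the derivatives of $a_*$ are moderate. Put $v=\chi\rho V$ and
$p=\pm\chi\Phi$, with the sign of $d\zeta/d\xi$. By Lemma~\ref{linear}, these satisfy
the system of Lemma~\ref{trace}, whose coefficients are $\rho b$, $A=a_*h/\rho$, and
$\pm a_*\beta$, extended in $t$ with the same bounds. The sources satisfy
\[
\pm r_1=\chi\rho R-a\beta(\chi\rho)_tV,\qquad
|\partial_tr_1|+|r_2|\le Le^{\theta T/2}\big(|\Phi|+\sqrt a\,|W|+|V|+\ell\big).
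\]
By \eqref{poincare} for $j+1$, we get $\mathcal E\le LX_{j+1}+Ce^{Cj}$. On each edge,
$\|v\|_{H^{-1}}\le Ce^{Cj}$ by $(\mathrm H_{s-1})$, because $V$ is the derivative of
$\partial_t^{s-1}y$. So Lemma~\ref{trace} gives, whenever $1/\eta$ is moderate,
\begin{equation}\label{Vtrace}
\|\chi V\|_{H^{1/2}}^2\le\eta X_{j+1}+Ce^{Cj}\qquad
\text{at }\zeta=\zeta_j\text{ and }\zeta=\zeta'.
\end{equation}

Now we use the rule segments. In the strip, $\Phi$ does not depend on $\zeta$.
Integrating \eqref{Veq} across the strip therefore expresses $\Phi$ through the two
endpoints:
\[
\Phi\int_{\zeta_j}^{\zeta'}\rho b\,d\zeta
=\Big[\rho V\Big]_{\zeta_j}^{\zeta'}-\int_{\zeta_j}^{\zeta'}\rho R\,d\zeta .
\]
The reciprocal of the integral on the left has moderate supremum and Lipschitz
constant. After multiplication by $\chi$, the last term has $L^2$ norm at most
$Ce^{Cj}$, and squared $H^1$ norm at most $LX_{j+1}+Ce^{Cj}$. Interpolating between
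these two, and using \eqref{Vtrace} with a smaller $\eta$, we find that
\eqref{Vtrace} also holds with $\Phi$ in place of $V$.

Finally, $fW\Phi=f_0\big((\chi V)_t-\frac\theta2T'\chi V\big)\chi\Phi$, and Lipschitz
functions are multipliers of $H^{1/2}$. Each of the three integrals is thus at most
$L\big(\|\chi V\|_{H^{1/2}}^2+\|\chi\Phi\|_{H^{1/2}}^2\big)$. Choose $\eta$ to be a
small multiple of $1/(jL)$.
\end{proof}

\section{Spindles Carry No Short Waves}

Energy can still enter $\Omega_j$ from the direction of the tip. But on its way it
must pass through a zone where all the channels with $|i|\le j$ are fading, and there
it is damped.

\begin{lemma}\label{energy}
There is a constant $C_0$, independent of $\theta$, such that on $Q_{j+1}$
\[
E_j'\ge\Big[2\rho W\Phi-\frac{\rho\beta}h\Phi^2\Big]_{-\zeta_j}^{\zeta_j}
+D_j-C_0T^2E_j-\Lambda_j,\qquad
D_j:=\frac1{C_0}\int_{-\zeta_j}^{\zeta_j}|a_y|\,W^2\,d\zeta .
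\]
\end{lemma}

\begin{proof}
Differentiating \eqref{Veq} in $t$ gives
\[
(\rho W)_\zeta=\rho\,(b\Phi_t+a\beta W_t)+O\big(|\Phi|+|V|+T^Ca|W|+\ell\big).
\]
Multiply this by $\Phi$, and add $\rho W$ times \eqref{Phieq}. In the term
$\rho a\beta W_t\Phi$, use \eqref{Phieq} again to replace $aW_t$ by $\Phi_\zeta/h$.
The result is
\[
\partial_\zeta\Big(\rho W\Phi-\frac{\rho\beta}{2h}\Phi^2\Big)
=\tfrac12\,\partial_t\big(\rho(b\Phi^2+ahW^2)\big)
+(s+\tfrac32)\,\rho\,a_yhy_tW^2+\mathrm{Err},
\]
where
\[
|\mathrm{Err}|\le C\big(\Phi^2+aW^2+V^2+T^Ca|W||\Phi|+|S|(|W|+|\Phi|)+\ell^2\big).
\]
By Lemma~\ref{spindle}(a), $T^C\sqrt a$ is bounded. So
$|\mathrm{Err}|\le C(\Phi^2+aW^2+V^2+\ell^2)$. Integrate in $\zeta$, and use
$b\asymp T^{-2}$, inequality \eqref{poincare}, and $a_y\le0$.
\end{proof}

\begin{theorem}\label{induction}
Statement $(\mathrm H_s)$ holds for every $s$.
\end{theorem}

\begin{proof}
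We continue the induction. Choose $\theta$ so that $\theta T'\ge(C_0+1)T^2$, and let
$j\ge2$. Let $f_1(t)$ be nondecreasing, rising from $0$ at the lower end of
$Q_{j+1/2}$ to $1$ at the lower end of $Q_j$. For $\tau=10j+11$ or $10j+14$, let
$f_2(t)$ fall from $1$ to $0$ as $T$ runs over $[\tau,\tau+1]$, with
$|f_2'|\le CT^2$. Multiply Lemma~\ref{energy} by $e^{\theta T}f_1f_2$ and integrate
by parts. The derivative of $f_1$ has a favorable sign, and Proposition~\ref{flux}
bounds the boundary terms. We obtain
\begin{equation}\label{weighted}
\int e^{\theta T}f_1f_2\,(T^2E_j+D_j)\,dt
\le C\int_{\tau\le T\le\tau+1}e^{\theta T}T^2E_j\,dt+\frac{CX_{j+1}}j+Ce^{Cj}.
\end{equation}

First take $\tau=10j+14$. The right side is at most $CX_{j+1}+Ce^{Cj}$. In the zone
$Z=\{10j+10\le T\le10j+14\}$, Lemma~\ref{spindle}(c) gives $|a_y|\ge T^2a\log j/C$
for $|\zeta|\le\zeta_j$. Therefore
\begin{equation}\label{potential}
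\int_Z\int_{-\zeta_j}^{\zeta_j}e^{\theta T}T^2\,aW^2\,d\zeta\,dt
\le\frac{CX_{j+1}}{\log j}+Ce^{Cj}.
\end{equation}

Next we show that the other half of the energy is just as small. Let
$f=e^{\theta T}T^2f_3$, where $0\le f_3\le1$ is supported in $Z$, equals $1$ for
$10j+11\le T\le10j+12$, and has $|f_3'|\le CT^2$. By \eqref{Veq},
\[
\partial_\zeta(\rho V\Phi)=\rho\,(b\Phi^2+a\beta W\Phi+R\Phi+V\Phi_\zeta).
\]
Integrate this against $f$ over $|\zeta|\le\zeta_j$. Substitute \eqref{Phieq}, and
integrate the term $f\rho ahVW_t$ by parts in $t$. This shows that
$\iint f\rho b\Phi^2$ equals $\iint f\rho ahW^2$, plus boundary terms covered by
Proposition~\ref{flux}, plus an error of at most
\[
C\int_Z\int e^{\theta T}T^C\big(a|W||\Phi|+a|V||W|+|V||S|+|R||\Phi|\big)\,d\zeta\,dt .
\]
On $Z$, the function $a$ is smaller than any power of $1/j$, and $R$ is lower order.
So Young's inequality and \eqref{poincare} bound the error by
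$CX_{j+1}/j+Ce^{Cj}$. Together with \eqref{potential}, this gives
\[
\int_{10j+11\le T\le10j+12}e^{\theta T}T^2E_j\,dt\le\frac{CX_{j+1}}{\log j}+Ce^{Cj}.
\]

Now take $\tau=10j+11$ in \eqref{weighted}. Since $f_1f_2=1$ on $Q_j$, we conclude
\begin{equation}\label{contract}
X_j\le\frac C{\log j}\,X_{j+1}+Ce^{Cj}.
\end{equation}
Increase $C$ so that $C\ge10\theta+1$, and choose $j_0$ with $C/\log j_0\le e^{-C-1}$.
Because $u$ is smooth on a neighborhood of the closed spindle, $X_j\le C_ue^{Cj}$ for
some finite constant $C_u$ depending on $u$. Iterate \eqref{contract} $k$ times from
any $j\ge j_0$. The term containing $C_u$ is at most $C_ue^{Cj-k}$, which tends to
zero. The other terms form a geometric series. Hence $X_j\le2Ce^{Cj}$, with no
dependence on $u$. For $j<j_0$ use $X_j\le X_{j_0}$. With \eqref{poincare}, this
proves $(\mathrm H_s)$.
\end{proof}

\begin{corollary}\label{bounds}
Let $r_0=10^{-4}$. For every $n$ and every small $\delta>0$ there is a constant
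$C_\delta$, independent of $\sigma$, $u$, and large $\lambda_*$, such that
$|D^nu|\le C_\delta$ at all points of $B_{r_0}$ where $|t-t_0|\ge\delta$.
\end{corollary}

\begin{proof}
The points with $t\ge t_0+\delta$ lie in $\Omega_1$. There,
Theorem~\ref{induction} bounds every $t$-derivative of $y$ and $\varphi$, as in the
proof of Lemma~\ref{linear}. The system \eqref{eqs} then bounds all mixed
derivatives. Since $y_t\asymp1$ and $w\asymp1$ on $B_{r_0}$, we can change back to
$(x,y)$ and obtain bounds for all derivatives of $q$ and $\psi$, hence of $Du$. For
$t\le t_0-\delta$, apply the same argument after the reflection $y\mapsto-y$, which
preserves the standing assumptions.
\end{proof}

\section{Nonexistence of the Bumped Spindle}\label{bump}

We now show that the bump emits a short wave, contradicting Corollary~\ref{bounds}.

\begin{proposition}\label{gadget}
For all $M$, $k$, and $\eps'>0$, there is a smooth $\mu\ge0$ supported in $B_2$, with
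$\|\mu\|_{C^k}\le\eps'$, that has the following property. If $|\sigma|\le1$ and
$\Delta\sigma=\mu$ on $B_3$, then the metric $e^{2\sigma}(dx^2+dy^2)$ has no $M$-tame
solution of \eqref{darboux}.
\end{proposition}

\begin{proof}
Take $m=k+10$, and fix $\eps$ small enough for the preceding sections and for
$\|\mu_0\|_{C^k}\le\eps'/2$. Put $\mu=\mu_0+\Delta\sigma_1$. For large $\lambda_*$
this is nonnegative and has $C^k$ norm at most $\eps'$. We will choose $\delta$ small
and then $\lambda_*$ large. In this proof $C$ does not depend on $\delta$, while
$C_\delta$ may. Suppose $u$ is $M$-tame.

Let $\mathcal H$ be the matrix of $\nabla^2u$ in the coordinates $(x,y)$. It is
$D^2u$ plus a term bilinear in $D\sigma$ and $Du$, and \eqref{darboux} reads
\begin{equation}\label{coords}
\det\mathcal H=-(e^{2\sigma}-|Du|^2)\,\Delta\sigma .
\end{equation}
On $B_{r_0}$ we have $\det\mathcal H\le-1/C$, so $\mathcal H$ has two uniformly
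transversal null directions. If $Y$ is a unit null vector, then
$\mathcal H(\nabla u,Y)^2=-\det\mathcal H\,|\nabla u\wedge Y|^2$. Tameness bounds
$|\mathcal H(\nabla u,\nabla u)|$ from below, and hence also $|\nabla u\wedge Y|$. So
$|dt(Y)|=|\mathcal H(\nabla u,Y)|/|\nabla u|^2\ge1/C$.

We may therefore choose null vector fields $Y_\pm$ with $dt(Y_\pm)=1$, bounded in
$C^1$, with $|Y_\pm|\le C_1$. Let
\[
\mathcal R=\{\,|t-t_0|\le\delta,\ \ |z|\le C_1(t-t_0+3\delta)\,\},
\]
which lies in $B_{r_0}$ for small $\delta$. From any point of $\mathcal R$, both flows
reach the level $t=t_0+\delta$ without leaving $\mathcal R$.

Apply a derivative $\partial$ of order $n$ to \eqref{coords}, where $10\le n\le m$.
The cofactor matrix of $\mathcal H$ is a multiple of the principal part of $Y_+Y_-$.
So
\begin{equation}\label{transport}
Y_\pm(Y_\mp\,\partial u)=\varsigma\,\partial\Delta\sigma+O(|D^{n+1}u|)+\mathcal P ,
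\end{equation}
where $\varsigma$ is uniformly Lipschitz and $|\varsigma|\asymp1$. The constant in the
$O(\cdot)$ term does not depend on $\delta$. If the derivatives of $u$ up to order $n$
are at most $C_\delta$, then $|\mathcal P|\le C_\delta(1+|D^{n+1}\sigma|)$.

A flow line spends time $O(1/\lambda_*)$ in the support of the bump. So the integral of
$|D^i\sigma|$ along it is at most $C(1+\lambda_*^{i-m-1})$. The quantities
$Y_\pm\partial u$ together control $D^{n+1}u$, and Corollary~\ref{bounds} bounds them
on $t=t_0+\delta$. Integrate \eqref{transport} down from that level. For small
$\delta$, the $O(\cdot)$ term can be absorbed. By induction on $n$, we find on
$\mathcal R$ that
\[
|D^nu|\le C_\delta\quad(n\le m),\qquad |D^{m+1}u|\le C\lambda_*+C_\delta .
\]

Let $(\omega_1,\omega_2)$ be a unit normal to $Y_+(0)$. Choose $i$ with
$|\omega_i|\ge1/\sqrt2$, and take $\partial=\partial_i^m$. The integral of
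$\partial\Delta\chi_1$ over the line $\omega\cdot z=r$ is
$\omega_i^m\,\widehat\chi^{\,(m+2)}(r)$, where $\widehat\chi$ is the Radon transform of
the radial function $\chi_1$. Since $\widehat\chi$ is nonzero and compactly supported,
we can fix $r\in(-1,1)$ with $\widehat\chi^{\,(m+2)}(r)\ne0$.

Follow the flow line of $Y_+$ through $r\omega/\lambda_*$ from $t=t_0+\delta$ to
$t=t_0-\delta$. It stays in $\mathcal R$. Inside the bump it is within
$O(\lambda_*^{-2})$ of a straight line parallel to $Y_+(0)$. So the integral of
$\varsigma\,\partial\Delta\sigma$ along it has absolute value at least
$\lambda_*/C-C$. By \eqref{transport}, the values of $Y_-\partial u$ at its two ends
differ by at least
\[
\lambda_*/C-C\delta\lambda_*-C_\delta .
\]
But Corollary~\ref{bounds} bounds both values by $C_\delta$. Choosing $\delta$ small and
then $\lambda_*$ large gives a contradiction. Neither choice depends on $\sigma$ or $u$.
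\end{proof}

\section{Nonexistence of Local Immersions}

It remains to arrange the spindles so that every immersion must meet one on which it is
tame.

\begin{theorem}\label{main}
There is a complete $C^\infty$ metric on $\R^2$, with $K\le0$ everywhere and $K=0$
outside a compact set, such that no neighborhood of the origin has a $C^\infty$
isometric immersion in $\R^3$.
\end{theorem}

\begin{proof}
For $n\ge1$, let $U_n$ be the closed disk with center $2^{-n}$ and radius $2^{-n-2}$.
These disks are disjoint. On each boundary circle choose a countable dense set of
\emph{marked} points.

Enumerate all triples $(p,M,o)$, where $p$ is a marked point, $M$ is a positive integer,
and $o\in\{1,i\}$. For each triple in turn, choose a closed disk with center $z_0$ and
radius $3r<1$, contained in $B_1$ and within distance $1/M$ of $p$. Choose it disjoint
from the origin, from all the $U_n$, and from the disks already chosen. This is possible
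because those finitely many disks do not contain $p$.

In this disk use the coordinate $z'=(z-z_0)/(ro)$. Place there the density
$r^{-2}\mu(z')$, where $\mu$ comes from Proposition~\ref{gadget} with $M/r$ in place of
$M$. In the interior of each $U_n$, place a nonzero, nonnegative, compactly supported
smooth density.

Enumerate all these densities. We may make the $k$th one smaller than $2^{-k}/100$ in
$C^k$. Their sum $\mu_*$ is then smooth, nonnegative, and supported in $\overline{B_1}$.
Let $\sigma=\frac1{2\pi}\log|z|*\mu_*$ and $g=e^{2\sigma}(dx^2+dy^2)$. Then
$K=-e^{-2\sigma}\mu_*\le0$. Also $|\sigma|\le1$ on $B_1$, and $\sigma$ is bounded below on
$\R^2$, so $g$ is complete. Finally,
\begin{equation}\label{total}
-4\pi<\int_{U_n}K\,dA<0\qquad\text{for every }n .
\end{equation}

Suppose $X$ is a smooth isometric immersion of a neighborhood of the origin. This
neighborhood contains some $U_n$ in its interior. We claim that $\II$ vanishes at every
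marked point $p$ of $\partial U_n$.

If not, let $\mathbf v$ be a unit principal direction at $p$ with nonzero curvature. Put
$\mathbf e=(\mathbf n(p)+\mathbf v)/\sqrt2$ and $u=X\cdot\mathbf e$. At $p$ we have
$|\nabla u|=1/\sqrt2$ and
\[
dq(\nabla u)=\II(\mathbf v,\mathbf v)/\sqrt2\ne0 .
\]
After rotating the coordinates by one of the two choices of $o$, we also have
$|q_x|\le|q_y|\ne0$ at $p$. So the inequalities in the definition of tameness hold on a
neighborhood of $p$, for all large $M$. For large $M$, that neighborhood contains the disk
of the triple $(p,M,o)$. In the coordinate $z'$, the function $u/r$ is then an
$(M/r)$-tame solution for the metric $e^{2\sigma}|dz'|^2$, and $\Delta_{z'}\sigma=\mu$ on
$B_3$. This contradicts Proposition~\ref{gadget} and proves the claim.

By continuity, $\II=0$ on all of $\partial U_n$, so $\mathbf n$ is constant on this circle.
The Gauss map thus descends to the sphere $U_n/\partial U_n$, and $\int_{U_n}K\,dA$ is
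$4\pi$ times its degree. This contradicts \eqref{total}.
\end{proof}

In particular, Poznyak's theorem on geodesic disks does not extend from $K<0$ to $K\le0$
in the smooth category.

\section{Finitely Smooth Immersions}

Theorem~\ref{main} excludes $C^\infty$ immersions only. All the constants in the proof
depend on just ten derivatives of the immersion. Further smoothness is used to justify the
differentiations and to make $C_u$ finite in Theorem~\ref{induction}. We conjecture that
these steps can be carried out with difference quotients, so that a metric of this kind has
no local $C^{10}$ immersion.

The $C^2$ case looks different. Such an immersion could carry waves of large amplitude at
every scale, and we do not know whether flat strips can keep them out.

\end{document}
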